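\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\fr}{\mathfrak}
\newcommand{\cl}{\mathcal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{On time-periodic wave maps in compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Mathematics Subject Classification.} 53C43, 37K20, 35B10. December 2026.}

\begin{document}
\begin{abstract}
We show that every smooth wave map from the Lorentzian cylinder into a compact symmetric space is a $C^\infty$-limit of wave maps that are periodic in time. In particular, periodic orbits are dense in the energy space of the $\mathrm{O}(n)$ sigma model and of every compact principal chiral model on the circle.
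\end{abstract}
\maketitle

\section*{Introduction}

The wave map equation $\nabla_t\phi_t=\nabla_x\phi_x$ describes the motion of a closed curve $\phi(\cdot,t):\R/\Z\to N$ in a compact Riemannian manifold. Smooth solutions exist for all time \cite{Gu}. If $N$ is a symmetric space, the equation is integrable \cite{Poh,ZM}, and the solutions whose spectral curve has finite genus are called finite gap. For the non-linear Schr\"odinger hierarchy, Grinevich \cite{Gri} and Klein and Kilian \cite{KK1,KK2} approximated all closed curves in the space forms of dimension two and three by closed finite gap curves. Klein \cite{Kle} obtained a related result for the sinh-Gordon equation. Theorems of this kind show that a dense set of motions is governed by finite-dimensional systems. They leave open the stronger question, which goes back to Poincar\'e, whether the motions that close up in time are dense. We answer this question for wave maps.

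\medskip
\textbf{Theorem.} Let $N$ be a compact Riemannian symmetric space. Every smooth wave map $\R/\Z\times\R\to N$ is the limit, in $C^\infty$ on compact sets, of wave maps that are periodic in time.
\medskip

This covers spheres, projective spaces, Grassmannians and compact Lie groups, with data of any size. The statement fails for $N=\R$, where the mean velocity is conserved. One consequence is that a Baire generic wave map is recurrent. Not every wave map is, as the homoclinic solutions of Shatah and Strauss \cite{SS} and of Terng and Uhlenbeck \cite{TU} show.

A doubly periodic solution satisfies two closing conditions. As in Hitchin's work on harmonic tori \cite{Hit}, they concern the periods of two differentials $dp$ and $dq$ on the spectral curve. For $N=\mathbb S^3$, finite gap solutions that close in space were studied in \cite{KMMZ,DV}, and Dorey and Vicedo \cite{DV} suggested that they approximate all motions. The closest results on the second closing condition that we know of are for hyperelliptic spectral curves of fixed genus. Carberry and Schmidt \cite{CS} proved that constant mean curvature tori in $\mathbb S^3$ are dense among the spectral data of finite type planes. Krichever, and Bikbaev and Kuksin, proved that the frequencies of finite gap Korteweg--de Vries solutions are non-degenerate, see \cite{BK}.

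Our first step is a counterpart of the theorem of Klein and Kilian for wave maps. In place of their perturbed Fourier coefficients, we perturb the potential so that its formal diagonalisation \cite{DS} converges. We take from \cite{KK2} the idea that a degenerate closing condition forces spectral data of low degree. The main difficulty is the second step: to make the periods of $dq$ rational while those of $dp$ stay fixed. The available deformations are isoperiodic in the sense of \cite{GS}. On the level of spectral curves they have exactly as many parameters as there are periods to adjust, and the period map may degenerate. We show that a persistent degeneracy can be lowered by opening a suitable double point of the spectral curve. Opening double points in order to construct tori goes back to Ercolani, Kn\"orrer and Trubowitz \cite{EKT}, see also \cite{Car}. Here it has to be done near arbitrary data and for every root system.

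Section 1 introduces potentials, extended frames and the monodromy. Section 2 contains the finite gap approximation. In Section 3 we deform finite gap monodromies, and in Section 4 we describe their spectral curves. Section 5 gives the closing condition in time and its linearisation. Section 6 treats the opening of a double point, and Section 7 completes the proof.

\section{Extended frames of wave maps}

Let $\fr u=\fr k\oplus\fr p$ be the eigenspace decomposition of a compact semisimple Lie algebra under an involution $\sigma$, where $\fr k$ contains no non-zero ideal of $\fr u$. Then $[\fr p,\fr p]=\fr k$ and $[\fr k,\fr p]=\fr p$. Let $\fr g=\fr u\otimes\C$, with Killing form $\langle\cdot,\cdot\rangle$ and conjugation $\tau$. We regard the adjoint groups $U\subset G$ as matrix groups, and let $K$ be the fixed group of $\sigma$ in $U$. Until Theorem \ref{T:main} the target is $U/K$.

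The group $\Gamma=\{1,\sigma,\tau,\sigma\tau\}$ acts on $G$ and $\fr g$. It acts on $\CP$ by $\sigma\lambda=-\lambda$ and $\tau\lambda=\bar\lambda$. The word \emph{equivariant} refers to these actions, and $\Gamma_\lambda$ is the stabiliser of $\lambda$.

Fix a maximal abelian subspace $\fr a\subset\fr p$ and an open Weyl chamber $\fr a^+$. Let $G_0$ be the centraliser of $\fr a$ in $G$. Write $\fr g=\fr g_0\oplus\fr m$, where $\fr m$ is the sum of the non-zero weight spaces of $\fr a$. These weights are imaginary and have no zeros on $\fr a^+$. The map $K/(K\cap G_0)\times\fr a^+\to\fr p$, $(k,a)\mapsto\Ad(k)a$, is a diffeomorphism onto the set of \emph{regular} elements. The other elements form finitely many submanifolds of codimension at least two \cite{Hel}.

Let $\fr t\supset\fr a$ be maximal abelian in $\fr u$, and put $\fr h=\fr t\otimes\C$ and $T=\exp\fr h$. By roots we mean those of $(\fr g,\fr h)$, and $W$ is their Weyl group. The class function $\Delta$ on $G$ with $\Delta|_T=\prod_\alpha(1-e^\alpha)$ is non-zero exactly at the regular semisimple elements.

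Put $x^\pm=x\pm t$. Let $\Phi:\R^2\to U$ be a lift of $\phi$, and write $\Phi^{-1}d\Phi=\cl A+B_+dx^++B_-dx^-$, with $\cl A$ valued in $\fr k$ and $B_\pm$ in $\fr p$. Then $\phi$ is a wave map if and only if
\begin{equation}\label{eq:flat}
\cl A+\lambda B_+\,dx^++\lambda^{-1}B_-\,dx^-
\end{equation}
is flat for all $\lambda\in\C^*$ \cite{Poh,ZM}. On the line $t=0$ we choose the lift so that $\Phi(x+1)=\Phi(x)\kappa$ for a constant $\kappa\in K$; a horizontal lift will do. After an isometry, $\Phi(0)=1$. We keep $\kappa$ fixed from now on.

A \emph{potential} is a smooth function of $x\in\R$ of the form
\begin{equation}\label{eq:L}
L=A+\lambda B_++\lambda^{-1}B_-,\qquad A\in\fr k,\quad B_\pm\in\fr p,
\end{equation}
with $L(x+1)=\kappa^{-1}L(x)\kappa$. Potentials carry the $C^\infty$-topology. The \emph{extended frame} $F$ and the \emph{monodromy} $M$ are defined by
$$F_x=FL,\qquad F(0,\lambda)=1,\qquad F(x+1,\lambda)=M(\lambda)F(x,\lambda)\kappa .$$
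Both are holomorphic and equivariant in $\lambda\in\C^*$. We call $L$ \emph{closed} if $M(1)=1$. Closed potentials correspond to pairs consisting of a lift $\Phi=F(\cdot,1)$ of a closed curve and an initial velocity $B_+-B_-$. In particular, every closed potential defines a wave map on the cylinder.

We call $L$ \emph{regular} if $B_\pm(x)$ is regular for all $x$. Then $B_\pm=\Ad(k_\pm)a_\pm$ with periodic $a_\pm:\R\to\fr a^+$. Taking horizontal lifts, we may assume $k_\pm(x+1)=\kappa^{-1}k_\pm(x)\theta_\pm$ with constants $\theta_\pm\in K\cap G_0$. The sign $+$ belongs to the pole $\lambda=\infty$, with coordinate $z=\lambda^{-1}$. The sign $-$ belongs to $\lambda=0$, with $z=\lambda$. We often drop the sign. Put
$$E_\pm(x)=\exp\Big(z^{-1}\int_0^xa_\pm\Big),\qquad \ell_\pm=\int_0^1a_\pm\in\fr a^+ .$$
A regular potential is \emph{finite gap} if at both poles there are equivariant $G$-valued maps $g_\pm(z)$ and $h_\pm(x,z)$, holomorphic at $z=0$, with
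\begin{equation}\label{eq:fg}
F=g_\pm E_\pm h_\pm\qquad\text{and}\qquad g_\pm^{-1}Mg_\pm\in G_0 .
\end{equation}
In that case
\begin{equation}\label{eq:Mpole}
M=g_\pm\,e^{\ell_\pm/z}\,m_\pm\,g_\pm^{-1},
\end{equation}
where $m_\pm=h_\pm(1,\cdot)\kappa^{-1}g_\pm$ is $G_0$-valued and holomorphic at $z=0$. Lemma \ref{L:z} will show that the spectral curve then has finitely many branch points.

A closed regular potential is called \emph{generic} if
\begin{itemize}
\item[(G)] $\Delta\circ M\not\equiv0$, and no non-zero polynomial $Y:\C\to\fr g$ of degree at most $6$ satisfies $\Ad(M)Y=Y$.
\end{itemize}

\begin{lemma}\label{L:generic}
The generic potentials are open and dense among the closed potentials.
\end{lemma}

\begin{proof}
Regularity is open. So is (G), because the polynomials in it form a finite-dimensional space. The $1$-jet of $(\Phi,B_+-B_-)$ determines $(B_+,B_-)$ by a submersion, so regularity is dense by Thom's transversality theorem.

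Choose finitely many elements of $U$ with $\Delta\ne0$ whose centralisers in $\fr g$ have zero intersection. List each of them seven times, as $g_1,\dots,g_n$, and fix $1=\lambda_0<\lambda_1<\dots<\lambda_n$. Consider the condition that $\Delta(M(\lambda_1))\neq0$ and that the map $Y\mapsto\big((\Ad M(\lambda_j)-1)Y(\lambda_j)\big)_j$ is injective on polynomials of degree at most $6$. It implies (G), it is the non-vanishing of a real analytic function of $L$, and it holds if $M(\lambda_j)=g_j$ for all $j\ge1$.

The closed potentials of class $C^k$ form a real analytic Banach manifold in which the smooth ones are dense. Its components correspond to the homotopy classes of the path $\Phi|_{[0,1]}$. So it suffices to find in each component a potential with $M(\lambda_j)=g_j$.

The vectors $(\lambda_jB)_{j=0}^n$ with $B\in\fr p$ generate the Lie algebra $\fr u^{n+1}$. Indeed, their brackets give $(\lambda_j^kX)_j$ for $X\in\fr p$ and odd $k$, and for $X\in\fr k$ and even $k\ge2$, and the numbers $\lambda_j^2$ are distinct. Hence every element of the universal cover of $U^{n+1}$ is a product of exponentials of these vectors. Run through such a product with a speed that vanishes near the corners and the ends. This gives a potential with prescribed $F(1,\lambda_j)$, $0\le j\le n$, and prescribed homotopy class.
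\end{proof}

\section{Approximation by finite gap potentials}

Let $L$ be regular, and write $L.u=u^{-1}Lu+u^{-1}u_x$. At each pole there is an equivariant gauge $u(x,z)$, holomorphic near $z=0$, with $u(x,0)=k(x)$, $u(x+1)=\kappa^{-1}u(x)\theta$ and
\begin{equation}\label{eq:formal}
L.u=a/z+C,\qquad C\text{ holomorphic at }z=0,\qquad C_{\fr m}=O(z^4).
\end{equation}
To obtain it, start with $u=k$. If $C_{\fr m}=O(z^n)$, then $\eta=-z(\ad a)^{-1}C_{\fr m}$ is $O(z^{n+1})$. Replacing $u$ by $ue^\eta$ changes $C$ by $-C_{\fr m}+O(z^{n+1})$. Four steps give \eqref{eq:formal}. Note that $C_0:=C(\cdot,0)$ takes values in $\fr k\cap\fr g_0$.

Fix an integer $s\ge1$. For small $r>0$, consider matrix-valued series $f=\sum_{n\ge0}f_n(x)z^n$ with $f_n\in H^s_{\rm loc}$ and $f(x+1)=\theta^{-1}f(x)\theta$, with the norm
$$\|f\|_s=\sum_n r^n\,\|f_n\|_{H^s[0,1]} .$$
They form a Banach algebra, with constants independent of $r$. Let $\cl X^s$ be the real subspace of equivariant $\fr m$-valued series. Define $\cl T:\cl X^{s+1}\to\cl X^s$ by
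$$\cl T\xi=\xi_x+[C_0,\xi]+z^{-1}[a,\xi-\xi_0].$$

\begin{lemma}\label{L:linear}
There are a constant $c$ and a sequence of radii $r\to0$ for which, at both poles, $\cl T$ has a right inverse $\cl S$ with
$$\|\cl Sf\|_s+r^{-1}\|(\cl Sf)_0\|_{H^s}+r\|\cl Sf\|_{s+1}\le c\,\|f\|_s .$$
\end{lemma}

\begin{proof}
We may ignore equivariance and average over $\Gamma$ at the end. On a weight space in $\fr m$ we have $\ad a=i\rho(x)$, with $\rho$ real and nowhere zero. Put $\cl D=(i\rho)^{-1}(\partial_x+\ad C_0)$. Use the coordinate $y=\int\rho\,dx$ and a parallel frame for $\partial_x+\ad C_0$ that diagonalises the unitary holonomy. Then $\cl D=-i\partial_y$. So the eigenvalues $\nu$ of $\cl D$ lie in finitely many real arithmetic progressions, and the $H^s$-norm is equivalent to a weighted $\ell^2$-norm of the coefficients in the eigenbasis. There are $\epsilon>0$ and arbitrarily small $r$ with $\big||\nu|-r^{-1}\big|\geq\epsilon$ for all eigenvalues, on all weight spaces and at both poles.

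After dividing $f$ by $i\rho$, the equation $\cl T\xi=f$ reads $\nu\xi_n+\xi_{n+1}=f_n$ on the $\nu$-eigenspace. It is solved by
$$\xi_n=\sum_{j=0}^{n-1}(-\nu)^jf_{n-1-j}\quad(|\nu|<r^{-1}),\qquad
\xi_n=\sum_{j\ge0}(-1)^j\nu^{-j-1}f_{n+j}\quad(|\nu|>r^{-1}).$$
These two operators are bounded in $\|\cdot\|_s$, because
$$\sum_j(r^{-1}-\epsilon)^jr^{j+1}=\sum_j(r^{-1}+\epsilon)^{-j-1}r^{-j}=\epsilon^{-1}.$$
Only the second contributes to $\xi_0$, whose norm is therefore at most $\sum_jr^{j+1}\|f_j\|_{H^s}$. The bound for $\|\xi\|_{s+1}$ follows from $\cl D\xi_n=f_n-\xi_{n+1}$.
\end{proof}

\begin{proposition}\label{P:fg}
Every generic potential is a limit of closed finite gap potentials.
\end{proposition}

\begin{proof}
We first disregard the closing condition. For $\xi=(\xi_+,\xi_-)\in\cl X^{s+1}_+\times\cl X^{s+1}_-$ put $b_\pm=(\Ad e^{\xi_{\pm,0}}-1)a_\pm$. Let $L_\xi$ arise from $L$ by replacing $B_\pm$ with $\Ad(k_\pm)(a_\pm+b_\pm)$. Since $\xi_{\pm,0}$ is $\fr k$-valued, this is a regular potential with the same $a_\pm$. At each pole
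$$u^{-1}(L_\xi-L)u=b/z+\cl K(b_+,b_-),$$
where $\cl K$ is linear, takes values in series holomorphic at $z=0$, and is bounded uniformly in $r$. Hence $L_\xi.(ue^\xi)-a/z$ is holomorphic. Its $\fr m$-component is
$$\Psi(\xi)=\Big[e^{-\xi}\Big(\frac{a+b}z+C+\cl K(b_+,b_-)\Big)e^\xi+e^{-\xi}\partial_xe^\xi\Big]_{\fr m}.$$
We regard $\Psi$ as a map into $\cl X_+^s\times\cl X_-^s$. Then $\|\Psi(0)\|_s=O(r^4)$, the second derivative of $\Psi$ is $O(r^{-1})$ on the unit ball, and
$$\Psi'(0)\xi=\cl T\xi+[C-C_0,\xi]_{\fr m}+\cl K\big([\xi_{+,0},a_+],[\xi_{-,0},a_-]\big)_{\fr m}.$$
Lemma \ref{L:linear} gives $\Psi'(0)\cl S=1+O(r)$. It also shows that, for a small constant $c'$, the derivative of $\Psi\circ\cl S$ is within $\frac12$ of the identity on the ball of radius $c'r^3$. For small $r$ the map $f\mapsto f-\Psi(\cl Sf)$ is a contraction of this ball. Its fixed point gives a zero $\xi=\cl Sf$ of $\Psi$ with $\|\xi\|_{s+1}=O(r^3)$. Thus $L_\xi\to L$ in $H^s$ as $r\to0$.

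The equation $\Psi(\xi)=0$ can be solved for $\xi_x$. It becomes an ordinary differential equation with smooth right hand side in the Banach space of power series that converge absolutely for $|z|\le r$. So $\xi$ and $L_\xi$ are smooth in $x$. With $\hat u=ue^\xi$ we have $L_\xi.\hat u=a/z+\hat C$, where $\hat C$ is holomorphic and $\fr g_0$-valued. Let $\hat F_x=\hat F\hat C$ with $\hat F|_{x=0}=1$, and put $g=\hat u|_{x=0}$. The extended frame of $L_\xi$ is $gE\hat F\hat u^{-1}$, and its monodromy is $g\,(E\hat F)|_{x=1}\,\theta^{-1}g^{-1}$. This proves \eqref{eq:fg}.

To restore the closing condition, we add a $\fr k$-valued function $\dot A$ to $A$ and conjugate $B_\pm$ by exponentials of $\fr k$-valued functions $\chi_\pm$. The first variation of $M(1)$ is
$$\int_0^1\Ad\Phi\,\big(\dot A+[\chi_+,B_+]+[\chi_-,B_-]\big)\,dx .$$
Suppose $Y_0\in\fr u$ is orthogonal to all these vectors. Then $Y=\Ad(\Phi^{-1})Y_0$ lies in $\fr p$ and commutes with $B_\pm$. So $Y_x=[Y,L]$ holds for every $\lambda$, which gives $\Ad(M)Y_0=Y_0$. By (G), $Y_0=0$. Hence these variations contain a family $L^\delta$, $\delta\in\R^{\dim U}$, for which $\delta\mapsto M^\delta(1)$ is a local diffeomorphism at $0$.

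All $L^\delta$ have the same $a_\pm$ and $\theta_\pm$. We apply the construction above to them, using the operator $\cl S$ of $L^0=L$. The only change is that $\Psi'(0)\cl S=1+O(r)+O(|\delta|)$. On a fixed small ball we obtain finite gap potentials that depend continuously on $\delta$ and converge to $L^\delta$ in $H^s$, uniformly in $\delta$. By Brouwer's degree theory they are closed for some parameters $\delta_r\to0$. As $s$ is arbitrary, the proposition follows.
\end{proof}

\section{Deformations of the monodromy}

From now on $L$ is a generic finite gap potential. Where $\Delta(M(\lambda))\ne0$, let $\fr z(\lambda)=\ker(\Ad M(\lambda)-1)$. This is a Cartan subalgebra.

\begin{lemma}\label{L:z}
The spaces $\fr z(\lambda)$ extend to a holomorphic $\Gamma$-invariant subbundle of $\CP\times\fr g$. Near the poles, $\Ad(g_\pm)\fr a\subset\fr z\subset\Ad(g_\pm)\fr g_0$. The set $\cl B$ of points where the fibre is not a Cartan subalgebra is finite and disjoint from $\R\cup\{\infty\}$.
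\end{lemma}

\begin{proof}
The generic kernel of a holomorphic family of matrices in one variable extends to a subbundle. This settles the extension over $\C^*$. Near a pole, $\fr z$ contains $\Ad(g)\fr a$ by \eqref{eq:Mpole}. Being abelian, it lies in $\Ad(g)\fr g_0$. So it equals $\Ad(g)\ker\big((\Ad m-1)|_{\fr g_0}\big)$, and it extends over $z=0$.

All fibres are abelian of dimension $\dim\fr h$. Those over $\R\cup\{\infty\}$ are complexifications of maximal abelian subalgebras of $\fr u$, so they are Cartan subalgebras. A fibre is a Cartan subalgebra exactly when it contains a regular semisimple element. Hence $\cl B$ is a proper analytic subset.
\end{proof}

Let $D$ be the principal divisor $[0]+[\infty]-[1]-[-1]$. Sections of $\fr z(D)$ may have simple poles at $0$ and $\infty$, and they vanish at $\pm1$. Let $\Omega\supset\cl B$ be a non-empty $\Gamma$-invariant union of finitely many open discs with disjoint closures in $\C\setminus\{0,\pm1\}$. We assume $\Delta\circ M\neq0$ on $\partial\Omega$, and put $\Omega'=\CP\setminus\overline\Omega$.

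Consider equivariant holomorphic sections $\eta$ of $\fr g$ over $\Omega$, and $\xi$ of $\fr z^\perp$ and $\zeta$ of $\fr z(D)$ over $\Omega'$, all of H\"older class $C^{1/2}$ up to the boundary. If
\begin{equation}\label{eq:glue}
Me^\eta=e^\xi Me^\zeta e^{-\xi}\qquad\text{on }\partial\Omega,
\end{equation}
then the two sides define an equivariant holomorphic map $\widetilde M:\C^*\to G$ with $\widetilde M(1)=1$.

\begin{lemma}\label{L:reconstruct}
For small solutions of \eqref{eq:glue}, $\widetilde M$ is the monodromy of a generic finite gap potential $\widetilde L$. Moreover $\widetilde L\to L$ as $(\eta,\xi,\zeta)\to0$.
\end{lemma}

\begin{proof}
At each pole the residue $\dot\ell$ of $\Ad(g^{-1})\zeta$ lies in $\fr g_0\cap\fr p=\fr a$, by equivariance. So $\widetilde M$ has the form \eqref{eq:Mpole} with $\tilde g=e^\xi g$ and $\tilde\ell=\ell+\dot\ell$. Let $\widetilde E$ be formed with $\tilde a=a+\dot\ell$.

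Call an equivariant holomorphic map $X:\C^*\to G$ a \emph{solution at $x$} if $(\tilde g_\pm\widetilde E_\pm(x))^{-1}X$ extends holomorphically, with values in $G$, to the respective pole. By Liouville's theorem, two solutions at $x$ differ by a constant right factor in $K$. The constant $1$ is a solution at $0$. If $X$ is a solution at $x$, then $\widetilde MX\kappa$ is a solution at $x+1$, by \eqref{eq:Mpole}.

For $x\in[-1,2]$ we look for a solution $X=FR$, with $R$ holomorphic between two fixed small circles around the poles. The condition is that $J_\pm R$ extends into the two discs, where
$$J_\pm=h_\pm^{-1}(\tilde g_\pm\widetilde E_\pm)^{-1}g_\pm E_\pm h_\pm .$$
On the circles, $J_\pm$ tends to $1$ with all $x$-derivatives. Normalise $(J_+R)(\infty)=1$. The linearisation of this Birkhoff problem at $J_\pm=1$ is uniquely solved by Cauchy integrals. So the implicit function theorem gives a unique $R$ near $1$. It is equivariant by uniqueness, it is smooth in $x$, and it tends to $1$ with all $x$-derivatives.

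Now $X(0)\in K$ and $X(x+1)=\widetilde MX(x)\kappa\,k(x)$ with $k(x)\in K$, where $X(0)$ and $k$ tend to $1$. Multiplying $X$ on the right by a $K$-valued function near $1$, we achieve $X(0)=1$ and $k(x)=1$ for $|x|<\frac14$. We then extend $X|_{[0,1]}$ to $\R$ by $X(x+1)=\widetilde MX(x)\kappa$. The function $\widetilde L=X^{-1}X_x$ is equivariant and has simple poles at $0$ and $\infty$, so it has the form \eqref{eq:L}. It is closed, satisfies \eqref{eq:fg} and tends to $L$. It is generic by Lemma \ref{L:generic}.
\end{proof}

Let $\cl M$ be the set of solutions of \eqref{eq:glue} in a sufficiently small neighbourhood of zero. We denote its elements by their monodromies $\widetilde M$. Over $\Omega'$ the bundle of $\widetilde M$ is $\tilde{\fr z}=\Ad(e^\xi)\fr z$, so $\widetilde{\cl B}\subset\Omega$. Let $\cl H$ be the real vector space of equivariant holomorphic sections of $\fr z^*(D)$ over $\CP$.

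\begin{proposition}\label{P:manifold}
The set $\cl M$ is a finite-dimensional manifold. The following statements hold at $M$, and likewise at every other point of $\cl M$.
\begin{itemize}
\item[(i)] For $\lambda\in\Omega$, the evaluation map $\cl M\to G^{\Gamma_\lambda}$ is transversal to the conjugacy class of $M(\lambda)$ in $G^{\Gamma_\lambda}$.
\item[(ii)] The map $T_M\cl M\to\cl H$, $\dot M\mapsto\langle M^{-1}\dot M,\cdot\,\rangle|_{\fr z}$, is onto.
\item[(iii)] Every $\Gamma_\lambda$-invariant $1$-jet of a section of $\fr z^*(D)$ at a point $\lambda\in\C^*$ is attained by an element of $\cl H$.
\end{itemize}
\end{proposition}

\begin{proof}
The linearisation of \eqref{eq:glue} at zero is
\begin{equation}\label{eq:cech}
(\eta,\xi,\zeta)\mapsto\big(\eta-(\Ad M^{-1}-1)\xi-\zeta\big)\big|_{\partial\Omega}.
\end{equation}
Near $\partial\Omega$, the map $(\xi,\zeta)\mapsto(\Ad M^{-1}-1)\xi+\zeta$ is a bundle isomorphism. We use it to glue $\fr z^\perp\oplus\fr z(D)$ over $\Omega'$ to $\fr g$ over $\Omega$, and obtain a holomorphic vector bundle $\cl E$ on $\CP$. The map \eqref{eq:cech} is its \v Cech differential. Its kernel and cokernel are the $\Gamma$-invariant parts of $H^0(\cl E)$ and $H^1(\cl E)$.

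Map the trivial bundle $\fr g$ to $\cl E$ by $\Ad M^{-1}-1$ over $\Omega$, and by the projection to $\fr z^\perp$ over $\Omega'$. Let $\cl I$ be the image sheaf and $\cl C=\cl E/\cl I$. As $\cl I$ is a quotient of a trivial bundle, $H^1(\cl I)=0$. Pairing $\eta$ and $\zeta$ with $\fr z$ defines a surjection $\cl C\to\fr z^*(D)$ whose kernel has finite support.

Condition (G) says that $H^0(\fr z\otimes\cl O(6))=0$. By Serre duality, $H^1(\fr z^*(D-S))=0$ for every effective divisor $S$ of degree at most $8$. Hence $H^1(\cl C(-S))=0$ as well. For $S=0$ this gives $H^1(\cl E)=0$, so $\cl M$ is a manifold by the implicit function theorem. It also follows that the maps
$$H^0(\cl E)\to H^0(\cl C)\to H^0(\fr z^*(D))\to\fr z^*(D)|_S\qquad\text{and}\qquad H^0(\cl C)\to\cl C|_S$$
are all onto. They remain onto on $\Gamma$-invariant parts. The fibre of $\cl C$ at $\lambda\in\Omega$ is $\fr g/(\Ad M(\lambda)^{-1}-1)\fr g$. Taking for $S$ the orbit of $\lambda$, counted once or twice, we obtain (i)--(iii).

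At another point of $\cl M$ we have, over $\Omega'$,
$$\widetilde M^{-1}\dot{\widetilde M}=(\Ad\widetilde M^{-1}-1)\chi+\Ad(e^\xi)\dot\zeta,\qquad \chi=(e^\xi)^{\textstyle\cdot}\,e^{-\xi}.$$
For small $\xi$, the map $\dot\xi\mapsto\chi\bmod\tilde{\fr z}$ is a bundle isomorphism. So the tangent space has the same description, with $\widetilde M$ in place of $M$. Since $\widetilde M$ satisfies (G), the same argument applies.
\end{proof}

We need a local form near the zeros of $\Delta$. Let $\mu_0\in T$ be such that $e^\beta(\mu_0)=1$ holds exactly for the two roots $\beta=\pm\alpha$. Let $X_0$ be a nilpotent element, possibly zero, of the subalgebra $\fr{sl}_2$ belonging to $\alpha$. The map
\begin{equation}\label{eq:slice}
G\times\ker\alpha\times\fr{sl}_2\to G,\qquad(g,H,X)\mapsto g\,\mu_0\exp(H+X)\,g^{-1}
\end{equation}
is a submersion at the points $(g,0,X_0)$. Indeed, $\Ad(\mu_0e^{X_0})-1$ is invertible on $(\ker\alpha\oplus\fr{sl}_2)^\perp$, and $\exp$ is a local diffeomorphism at $X_0$. Near these points the pull-back of $\Delta$ is a unit times $\det X$.

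Let $G'$ be the set of conjugates of all such elements $\mu_0e^{X_0}$ with $X_0\ne0$. It is open in $\{\Delta=0\}$, and $d\Delta\ne0$ on it. We call $M$ \emph{simple} if it meets $G'$ transversally at every point of $\cl B$.

\begin{lemma}\label{L:simple}
Almost every $\widetilde M\in\cl M$ meets $G'$ transversally at each zero of $\Delta\circ\widetilde M$ in $\Omega$. In particular it is simple.
\end{lemma}

\begin{proof}
The elements whose semisimple part lies in a given conjugacy class form a subvariety of codimension $\dim\fr h$ \cite{Ste}. So those on whose semisimple part two independent roots are trivial have codimension at least two. The conjugates of the elements $\mu_0$ have codimension three. Hence $\{\Delta=0\}\setminus G'$ is an algebraic set of codimension at least two. Its iterated singular loci divide it into finitely many submanifolds, each invariant under conjugation and under $\Gamma$.

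We apply the parametric transversality theorem to these submanifolds and to $G'$, using Proposition \ref{P:manifold}(i). We do this first on $\Omega\setminus(\R\cup i\R)$, with target $G$, and then on the parts of the two axes in $\Omega$. On an axis the source has real dimension one and the target is a real form of $G$. Each of our submanifolds meets that real form in a submanifold whose real codimension is the original complex codimension. In every case, almost all $\widetilde M$ avoid the small strata and are transversal to $G'$.
\end{proof}

\section{The spectral curve}

Let $M$ be simple. We use the Galois form of the spectral curve, compare \cite{Don}. Consider the pairs $(\lambda,\iota)$, where $\lambda\notin\cl B$ and $\iota:\fr h\to\fr z(\lambda)$ is induced by an element of $G$. They form a $W$-covering of $\CP\setminus\cl B$. Its smooth compactification $\pi:\Sigma\to\CP$ is the \emph{spectral curve}. We do not assume that it is connected. Put $Z=\pi^{-1}\{\pm1\}$.

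The group $\Gamma$ acts on $\Sigma$ by $(\lambda,\iota)\mapsto(\gamma\lambda,\gamma\iota\gamma^{-1})$. So $\widehat\Gamma=W\rtimes\Gamma$ acts on $\Sigma$ and on $\fr h$, preserving $\fr t$ and the lattice $\ker\exp\subset\fr t$. On $\Sigma$, equivariance refers to $\widehat\Gamma$. For real $\lambda$ we have $\iota(\fr t)\subset\fr u$, so $\tau$ fixes every point above the real axis.

Near $e\in\cl B$, a local section of \eqref{eq:slice} writes $M$ in terms of holomorphic functions $g,H,X$ of $\lambda$, where $\det X$ has a simple zero. Then $\fr z=\Ad(g)(\ker\alpha\oplus\C X)$. Above a disc around $e$, the curve $\Sigma$ consists of the $W$-translates of the disc given by
\begin{equation}\label{eq:local}
y^2=-\det X,\qquad\iota(H'+y\alpha^\vee)=\Ad(g)(H'+X)\quad(H'\in\ker\alpha).
\end{equation}
The reflection $s_\alpha$ acts on it by $y\mapsto-y$, and we call $\alpha$ the root of the ramification point $y=0$. Thus holomorphic sections of $\fr z$ correspond to $W$-equivariant holomorphic $\fr h$-valued functions on $\Sigma$. Locally these have the form $H'(\lambda)+b(\lambda)\,y\,\alpha^\vee$. Dually, sections of $\fr z^*$ correspond to functions $H'(\lambda)+b(\lambda)\,y^{-1}\alpha^\vee$.

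So $\cl H$ is the space of equivariant meromorphic functions $\Sigma\to\fr h$ that vanish on $Z$ and whose only poles are at most simple ones at the ramification points and above $0$ and $\infty$.

The eigenvalue map $\mu=\iota^{-1}(M)$ takes values in $T$. It is holomorphic above $\C^*$, because $\mu=\mu_0\exp(H+y\alpha^\vee)$ in \eqref{eq:local}, and it equals $1$ on $Z$. Put $dp=\mu^{-1}d\mu$. By \eqref{eq:Mpole}, its principal parts above the poles are $W$-translates of $d(\ell_\pm/z)$. At a ramification point with root $\alpha$ we have $\alpha(dp)\neq0$.

Let $dq$ be the unique $\fr h$-valued differential that has the principal parts of $dp$ above $\infty$, is holomorphic elsewhere, and has all its periods in $\fr t$. It is equivariant by uniqueness. Its $i\fr t$-component has a single-valued primitive $v$, which we make equivariant by averaging. Then $v$ vanishes at the fixed points of $\tau$, and in particular on $Z$. So the integrals of $dq$ along paths between points of $Z$ also lie in $\fr t$. They define the \emph{frequency}
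$$\omega(M)\in V:=H^1(\Sigma,Z;\fr t)^{\widehat\Gamma}.$$
We call a class \emph{rational} if a non-zero integer multiple of it takes values in $\ker\exp$. Rational classes are dense in $V$, because $\widehat\Gamma$ preserves this lattice.

We shall use the form
$$\varpi=\frac{\lambda\,d\lambda}{(\lambda^2-1)^2}.$$
It is real and invariant under $\lambda\mapsto-\lambda$. It has simple zeros at $0$ and $\infty$, and double poles at $\pm1$.

\begin{lemma}\label{L:dim}
We have $\dim\cl H=\dim V$.
\end{lemma}

\begin{proof}
Multiplication by $\pi^*\varpi$ identifies $\cl H$ with the equivariant $\fr h$-valued differentials whose only poles are at most simple ones on $Z$. Let $K_\Sigma$ be the canonical bundle. Compare the invariant parts of the exact sequences
\begin{gather*}
0\to H^0(K_\Sigma)\otimes\fr h\to H^0(K_\Sigma(Z))\otimes\fr h\to H^0(Z;\fr h)\to H^0(\Sigma;\fr h)\to0,\\
0\to H^0(\Sigma;\fr t)\to H^0(Z;\fr t)\to H^1(\Sigma,Z;\fr t)\to H^1(\Sigma;\fr t)\to0 .
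\end{gather*}
Taking the class of the $\fr t$-component is an equivariant isomorphism $H^0(K_\Sigma)\otimes\fr h\to H^1(\Sigma;\fr t)$. The involution $\tau$ fixes $Z$ pointwise, and $Z$ meets every component of $\Sigma$. So invariant elements of $H^0(Z;\fr h)$ and $H^0(\Sigma;\fr h)$ are $\fr t$-valued. The dimensions therefore agree.
\end{proof}

\section{The closing condition in time}

\begin{lemma}\label{L:closing}
If $M$ is simple and $\omega(M)$ is rational, then the wave map of $L$ satisfies $\phi(x,t+n)=\phi(x,t)$ for some integer $n\ge1$.
\end{lemma}

\begin{proof}
Choose an even $n>0$ such that $\frac n2\omega(M)$ takes values in $\ker\exp$. Integrating from $Z$, we get a single-valued equivariant map $\nu=\exp(\frac n2\int dq)$ into $T$. Near a ramification point write $\nu=\exp f(y)$. Then $\nu^2=\exp\big(f(y)+s_\alpha f(-y)\big)$, and this exponent corresponds to a holomorphic section of $\fr z$. Hence $M_*=\iota(\nu^2)$ is a holomorphic map $\C^*\to G$. By the choice of $dq$ and Lemma \ref{L:z}, the maps
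$$e^{-n\ell_+/z}\,g_+^{-1}M_*\,g_+\qquad\text{and}\qquad g_-^{-1}M_*\,g_-$$
extend holomorphically to the respective poles, with values in $G_0$.

Extend $\Phi$ to a lift of $\phi$ on $\R^2$. Extend $F$ accordingly, so that $F^{-1}dF$ is the form \eqref{eq:flat}, and use the coordinates $(x^+,x^-)$. Along the lines $x^\pm=\text{const}$, this form is holomorphic at the pole with the sign $\pm$. So \eqref{eq:fg} shows that $(g_\pm E_\pm(x^\pm))^{-1}F(x^+,x^-)$ is holomorphic at that pole, at every point of $\R^2$. It follows that
$$F(x^++n,x^-)^{-1}\,M_*\,F(x^+,x^-)$$
is holomorphic on $\CP$. Being equivariant, it is a constant in $K$. Since $M_*(1)=1$, the map $\phi$ has the period $(n,0)$ in these coordinates. It also has the period $(1,1)$. So it has the period $(n,-n)$, which is the time shift by $n$.
\end{proof}

For $\fr h$-valued meromorphic functions $P,Q$ on $\Sigma$ and a root $\alpha$, put
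$$w_\alpha(P,Q)=\alpha(P)\,\alpha(dq)-\alpha(Q)\,\alpha(dp).$$
Let $\cl N(M)$ be the space of pairs $(P,Q)\in\cl H\times\cl H$ such that
\begin{itemize}
\item[(a)] $Q$ is holomorphic above $0$, and $P-Q$ is holomorphic above $\infty$;
\item[(b)] at each ramification point, $w_\alpha(P,Q)$ is holomorphic for the root $\alpha$ of that point.
\end{itemize}
We write $p'=dp/d\lambda$ and $q'=dq/d\lambda$. Condition (b) says that the principal part of $(P,Q)$ at the ramification point is a multiple of that of $(p',q')$. If $P=0$, then $Q$ is holomorphic and vanishes on $Z$. So $P$ determines $Q$.

Now let $\Omega$ consist of small discs around the points of $\cl B$, disjoint from $\R$ and containing no other zeros of $\Delta\circ M$. All elements of $\cl M$ near $M$ are simple. Their spectral curves form a smooth family, and we identify them above $\Omega'$ by $\iota\mapsto\Ad(e^\xi)\iota$. The spaces $V$ are then identified as well, and $\omega:\cl M\to V$ is a smooth map. A dot denotes a derivative along $\cl M$ at fixed $\lambda$. The primitives $p$ and $q$ are taken from a point of $Z$.

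\begin{lemma}\label{L:kernel}
At each point $\widetilde M$ of this manifold $\cl M$, the map $\dot M\mapsto(\dot p,\dot q)$ sends $\ker d\omega$ onto $\cl N(\widetilde M)$. Moreover $\operatorname{rank}d\omega=\dim V-\dim\cl N(\widetilde M)$.
\end{lemma}

\begin{proof}
Above $\Omega'$ we have $\tilde\mu=\mu\exp(\iota^{-1}\zeta)$. So $\dot M\mapsto\dot p$ is the surjection onto $\cl H$ from Proposition \ref{P:manifold}(ii). Near a branch point $e$, both $p$ and $q$ are holomorphic in $\sqrt{\lambda-e}$ and smooth in the parameters. Hence $\dot p+\dot e\,p'$ and $\dot q+\dot e\,q'$ are holomorphic there. Thus $(\dot p,\dot q)$ satisfies (b), and it satisfies (a) by the definition of $dq$. The relative periods of $d\dot q$ are given by $\dot\omega$. If $\dot\omega=0$, then $\dot q$ is single-valued and vanishes on $Z$, so $(\dot p,\dot q)\in\cl N$.

Conversely, let $(P,Q)\in\cl N$, and let $\dot M$ be any tangent vector with $\dot p=P$. By (a) and (b), the differential $d\dot q-dQ$ is holomorphic. Its periods lie in $\fr t$, so it vanishes. Hence $\dot\omega=0$ and $\dot q=Q$. In particular $d\omega$ factors through a linear map $\cl H\to V$ whose kernel is isomorphic to $\cl N$. Lemma \ref{L:dim} gives the rank.
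\end{proof}

\section{Opening a double point}

Let $M$ be simple, and let $o\in\Sigma$ lie above $\lambda_0\in\R\setminus\{0,\pm1\}$. We call $o$ a \emph{double point for the root $\alpha$} if $\alpha(dp)\ne0$ at $o$, and $e^\beta(\mu(o))=1$ holds exactly for the roots $\beta=\pm\alpha$. The points $o$ and $s_\alpha o$ then have the same image under $(\lambda,\mu)$, and $\Delta\circ M$ has a double zero at $\lambda_0$.

\begin{proposition}\label{P:open}
Let $o$ be a double point for $\alpha$. Suppose that $w_\alpha(P_0,Q_0)$ does not vanish at $o$ for some $(P_0,Q_0)\in\cl N(M)$. Then $L$ is a limit of generic finite gap potentials whose monodromies $M_j$ are simple and satisfy $\dim\cl N(M_j)<\dim\cl N(M)$.
\end{proposition}

\begin{proof}
\emph{Step 1: The curves.} Let $\Omega$ consist of small discs centred at $\pm\lambda_0$ and at the points of $\cl B$, containing no other zeros of $\Delta\circ M$. Choose $M_j\to M$ in the corresponding manifold $\cl M$, with the property of Lemma \ref{L:simple}. Their potentials converge to $L$ by Lemma \ref{L:reconstruct}.

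The double zero at $\lambda_0$ splits into two simple zeros. By \eqref{eq:local} these are branch points. By Lemma \ref{L:z} they form a non-real pair $e_j,\bar e_j$. Apply \eqref{eq:slice} with $\mu_0=\mu(o)$ and $X_0=0$. It shows that above the disc around $\lambda_0$, the curve $\Sigma_j$ consists of the $W$-translates of the annulus
$$y_j^2=(\lambda-e_j)(\lambda-\bar e_j).$$
The reflection $s_\alpha$ acts on it by $y_j\mapsto-y_j$. This annulus degenerates to the two discs of $\Sigma$ around $o$ and $s_\alpha o$, with $y_j\to\lambda-\lambda_0$ on the first. Above $\Omega'$ we identify $\Sigma_j$ with $\Sigma$. For large $j$ this identification extends over any given compact set that avoids the centres of the discs.

\emph{Step 2: The differentials.} On such sets $dp_j\to dp$. We claim that also $dq_j\to dq$. Let $v_j$ be the primitive of the $i\fr t$-component of $dq_j$ that vanishes on $Z$, and put $c_j=1+\max_{\pi^{-1}\partial\Omega}|v_j|$. The function $v_j$ is harmonic except for poles above $\infty$, whose principal parts converge. By the maximum principle, $v_j/c_j$ is uniformly bounded outside any neighbourhood of these poles. So a subsequence converges. The limit is bounded near the points above the centres, and therefore extends harmonically over them.

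If $c_j\to\infty$ along the subsequence, the limit has no poles, vanishes on $Z$, and has maximum modulus $1$ above $\partial\Omega$. This is impossible. So the $c_j$ are bounded. Every limit of the $v_j$ has the principal parts of $v$ and vanishes on $Z$, so it equals $v$. This proves the claim.

The involution $\tau$ reverses each boundary circle of the annulus. The period of $dq_j$ over such a circle therefore lies in $\fr t\cap i\fr t=0$. The same holds for $dp_j$. As $\alpha(dp_j)$ and $\alpha(dq_j)$ are odd in $y_j$, we can write
$$\alpha(dp_j)=d(y_j\hat p_j),\qquad\alpha(dq_j)=d(y_j\hat q_j),$$
with $\hat p_j$ and $\hat q_j$ holomorphic in $\lambda$ on the disc. On the boundary circle, $y_j\hat q_j$ converges up to additive constants. These constants converge too, because $\oint\hat q_j\,d\lambda=0$ and $\oint d\lambda/y_j=2\pi i$. So $\hat q_j\to\hat q$ on the disc, and likewise $\hat p_j\to\hat p$. At $o$ we have $\alpha(p')=\hat p(\lambda_0)$ and $\alpha(q')=\hat q(\lambda_0)$.

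\emph{Step 3: The limit of $\cl N(M_j)$.} Let $(P_j,Q_j)\in\cl N(M_j)$ be bounded in $L^2(\pi^{-1}\partial\Omega)$. On the annulus, the components of $P_j$ and $Q_j$ in $\ker\alpha$ are holomorphic functions of $\lambda$. The remaining components are
$$\alpha(P_j)=\hat P_j/y_j,\qquad\alpha(Q_j)=\hat Q_j/y_j,$$
with $\hat P_j$ and $\hat Q_j$ holomorphic in $\lambda$. The analogous description holds above the other discs. Above $\Omega'$, the quotients of $P_j$ and $Q_j$ by $\lambda-\lambda^{-1}$ are holomorphic. The boundary values therefore give local bounds on both sides of $\partial\Omega$, and the maximum principle gives bounds across it. So a subsequence converges to a pair $(P,Q)$, uniformly above $\partial\Omega$. Also $\hat P_j\to\hat P$ and $\hat Q_j\to\hat Q$ on the disc.

The pair $(P,Q)$ satisfies all conditions defining $\cl N(M)$, except that it may have simple poles above $\pm\lambda_0$. Here (b) passes to the limit, because near a point of $\cl B$ the forms in (b) are holomorphic $1$-forms in $\lambda$ that converge on the boundary of the disc. The poles above $\pm\lambda_0$ are absent exactly when $\hat P(\lambda_0)=\hat Q(\lambda_0)=0$.

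On the annulus,
$$w_\alpha(P_j,Q_j)=\Big(\hat P_j\hat q_j'-\hat Q_j\hat p_j'+(\hat P_j\hat q_j-\hat Q_j\hat p_j)\,\frac{\lambda-\operatorname{Re}e_j}{y_j^2}\Big)\,d\lambda .$$
By (b), the function $\hat P_j\hat q_j-\hat Q_j\hat p_j$ vanishes at both $e_j$ and $\bar e_j$. Therefore
\begin{equation}\label{eq:double}
\hat P\hat q-\hat Q\hat p=O\big((\lambda-\lambda_0)^2\big).
\end{equation}

\emph{Step 4: The limit has no additional poles.} Consider the rational form
$$\Theta=\big(\langle P_0,Q\rangle-\langle Q_0,P\rangle\big)\,\varpi$$
on $\CP$. The bracket has double zeros at $\pm1$. By (a), it has at most simple poles at $0$ and $\infty$. By (b), it is holomorphic at the points of $\cl B$, since the principal parts of the two pairs are proportional there. So $\Theta$ can have poles only at $\pm\lambda_0$. The two residues are equal, because $\Theta$ is invariant under $\lambda\mapsto-\lambda$. By the residue theorem both vanish, which means that
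$$\hat P(\lambda_0)\,\alpha(Q_0(o))-\hat Q(\lambda_0)\,\alpha(P_0(o))=0 .$$
The value of \eqref{eq:double} at $\lambda_0$ is a second linear equation for $\hat P(\lambda_0)$ and $\hat Q(\lambda_0)$. Up to sign, the determinant of this system is $w_\alpha(P_0,Q_0)/d\lambda$ at $o$, which is non-zero. Hence $\hat P(\lambda_0)=\hat Q(\lambda_0)=0$, and $(P,Q)\in\cl N(M)$. Now \eqref{eq:double} gives
$$w_\alpha(P,Q)|_o=(\hat P'\hat q-\hat Q'\hat p)(\lambda_0)\,d\lambda=0 .$$
So every limit lies in the subspace of $\cl N(M)$ on which $w_\alpha$ vanishes at $o$. This subspace does not contain $(P_0,Q_0)$. Orthonormal systems in $\cl N(M_j)\subset L^2(\pi^{-1}\partial\Omega)$ subconverge to orthonormal systems in it. Thus $\dim\cl N(M_j)<\dim\cl N(M)$ for large $j$.
\end{proof}

\section{Time-periodic wave maps}

\begin{proposition}\label{P:rational}
Every non-empty open set $\cl U$ of closed potentials contains a generic finite gap potential whose monodromy is simple and has rational frequency.
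\end{proposition}

\begin{proof}
By Lemma \ref{L:generic} we may assume that all elements of $\cl U$ are generic. By Proposition \ref{P:fg} and Lemmas \ref{L:reconstruct} and \ref{L:simple}, the set $\cl U$ contains finite gap potentials with simple monodromy. Among these we choose one for which $\dim\cl N(M)$ is minimal.

Let $\cl M$ be the manifold of Lemma \ref{L:kernel}, so small that its potentials lie in $\cl U$. The rank of $d\omega$ is maximal at $M$. After shrinking $\cl M$, this rank and $\dim\cl N$ are constant. We will show that $\cl N=0$. Then $\omega$ is a submersion, so it attains a rational value, and the proposition follows.

\emph{Step 1: At every point of $\cl M$, we have $w_\alpha(P,Q)\equiv0$ for all $(P,Q)\in\cl N$ and all roots $\alpha$.} By Proposition \ref{P:manifold}(ii) and (iii), the map
$$\mu:\cl M\times\pi^{-1}(\R\setminus\{0,\pm1\})\to\exp\fr t$$
is a submersion. The set on which two independent roots are trivial has codimension two. So for almost every point of $\cl M$, the map $\mu$ avoids this set above $\R\setminus\{0,\pm1\}$. Fix such a point, a root $\alpha$ and a component of $\Sigma$.

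The differential $\alpha(dp)$ has a pole on this component. Otherwise $e^\alpha(\mu)$ would be holomorphic there, and hence equal to its value $1$ on $Z$. This contradicts (G). The pole lies above $0$ or $\infty$. As we approach it above the real axis, $\alpha(p)$ is imaginary and unbounded, and $\alpha(dp)\ne0$. So double points for $\alpha$ accumulate at the pole. By minimality and Proposition \ref{P:open}, the meromorphic form $w_\alpha(P,Q)$ vanishes at all of them. Hence it vanishes on the whole component.

By Lemma \ref{L:kernel}, the spaces $\cl N$ are the images of the fibres of the smooth bundle $\ker d\omega$. So the assertion extends to all of $\cl M$ by continuity.

\emph{Step 2: The zeros of $p'$.} Fix a simple ideal of $\fr g$, with Cartan subalgebra $\fr h_1\subset\fr h$. Let $\fr z_1$ be the corresponding summand of $\fr z$. From now on, $p,q,P,Q$ stand for their components in $\fr h_1$. Then $p',q',P,Q$ are holomorphic sections of $\fr z_1^*$ over $\C^*$.

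At the branch points whose root belongs to the ideal, the section $p'$ is non-zero. Near every other point of $\C^*$, the branches of $p$ and $q$ are holomorphic functions of $\lambda$. The components of $\ell_\pm$ in $\fr h_1$ are non-zero. Otherwise the roots of the ideal would vanish on $\fr a$, and the ideal would lie in $\fr k\otimes\C$.

By Proposition \ref{P:manifold}(ii) and (iii), the variation of $p'$ at any of those other points is arbitrary, subject only to invariance under $\Gamma_\lambda$. This includes the points $\pm1$, where $\dot p$ vanishes but its derivative is free. The invariance either imposes no condition or, on an axis, confines $p'$ to a real form. We apply parametric transversality on the axes and on their complement, as in Lemma \ref{L:simple}. It follows that for almost every point of $\cl M$:
\begin{itemize}
\item if $\dim\fr h_1\ge2$, then $p'$ has no zeros in $\C^*$;
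\item if $\dim\fr h_1=1$, then $p'$ has only simple zeros in $\C^*$, and $p'(1)\ne0$.
\end{itemize}
We pass to a point of $\cl M$ where this holds for every simple ideal, and let $(P,Q)$ be the component of an element of $\cl N$.

\emph{Step 3: We have $P=fp'$, where $f$ is a rational function without poles in $\C^*$.} Suppose first that $\dim\fr h_1\ge2$. A quadratic form that vanishes on an irreducible root system is zero. To see this, evaluate it on the sums of simple roots along the segments of the Dynkin diagram, and use induction on their length. So Step 1 gives $P\cdot q'=Q\cdot p'$ in the symmetric algebra of $\fr h_1$.

If $q'=\varphi p'$ held identically, then $\varphi$ would be holomorphic on $\CP$, with $\varphi(0)=0$ and $\varphi(\infty)=1$. So $p'$ and $q'$ are independent at a general point. Unique factorisation then gives $P=fp'$. The function $f$ is rational, and it has no poles in $\C^*$ because $p'$ has no zeros there.

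Now suppose that $\dim\fr h_1=1$, and identify $\fr h_1$ with $\C$. Assume that the rational function $f=P/p'$ has a pole $\lambda_*\in\C^*$. Then $p'$ has a simple zero at $\lambda_*$, and $P(\lambda_*)\ne0$. Since $d\omega$ has constant rank, there is a path in a fibre of $\omega$, with parameter $\epsilon$, whose initial velocity gives $(P,Q)$. Along this path, Step 1 gives
$$\partial_\epsilon p\,\partial_\lambda q=\partial_\epsilon q\,\partial_\lambda p .$$
This identity is invariant under $\epsilon$-dependent changes of the coordinate $\lambda$. Near $\lambda_*$ choose a coordinate $u$ in which $p=p_*(\epsilon)+u^2$, and write $q=\sum_kq_k(\epsilon)u^k$. The identity becomes
$$(k+1)\,\dot p_*\,q_{k+1}=2\,\dot q_{k-1}\qquad(k\geq0,\ q_{-1}=0).$$
Here $\dot p_*(0)=P(\lambda_*)\ne0$. By induction, all odd coefficients $q_k$ vanish for all small $\epsilon$. So near $\lambda_*$, the function $q$ is a holomorphic function of $p$.

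The functions $\varphi=dq/dp$ and $\psi=(d\varphi/dp)^2$ are rational in $\lambda$, and $\varphi$ is not constant. By L\"uroth's theorem, $\C(\varphi,\psi)=\C(\varrho)$ for a rational function $\varrho$. Near $\lambda_*$, this function depends only on $p$, so $\lambda_*$ is a critical point of $\varrho$. The quadratic differentials
$$dq^2=\varphi^2\psi^{-1}d\varphi^2\qquad\text{and}\qquad(dp-dq)^2=(1-\varphi)^2\psi^{-1}d\varphi^2$$
are pull-backs under $\varrho$. A pull-back has a pole of order greater than two at a point exactly when the original differential has one at the image point. The only such pole of $dq^2$ is $\infty$, and the only such pole of $(dp-dq)^2$ is $0$. So $\{0\}$ and $\{\infty\}$ are fibres of $\varrho$. Hence $\varrho$ is a M\"obius transform of a power of $\lambda$, and has no critical point in $\C^*$. This contradiction completes Step 3.

Finally, $P$ has at most simple poles at $0$ and $\infty$, and $p$ has exactly simple poles there. So $f=O(\lambda)$ at both points, and $f$ is a constant multiple of $\lambda$. Since $P(1)=0$ and $p'(1)\neq0$, we get $f=0$. This holds for every simple ideal, so $\cl N=0$.
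\end{proof}

\begin{theorem}\label{T:main}
Let $N$ be a compact connected Riemannian symmetric space, and let $\phi:\R/\Z\times\R\to N$ be a smooth wave map. Then there are smooth wave maps $\phi_j:\R/\Z\times\R\to N$ and integers $n_j\ge1$ such that $\phi_j(x,t+n_j)=\phi_j(x,t)$ and $\phi_j\to\phi$ in $C^\infty$ on compact sets.
\end{theorem}

\begin{proof}
On bounded time intervals, smooth solutions depend continuously on their Cauchy data. So it suffices to approximate these data. For $N=U/K$ this is done by Proposition \ref{P:rational} and Lemma \ref{L:closing}.

In general $N=(N_1\times\R^k)/\Pi$, where $N_1$ is a point or the finite universal cover of a space $U/K$ as in Section 1. Each element of $\Pi$ acts on $N_1$ as a deck transformation over $U/K$, and on $\R^k$ as a translation \cite[Section 8.3]{Wol}. The elements that act trivially on $N_1$ form a lattice $\Pi_0\subset\R^k$. Lift $\phi$ to a pair $(\phi^1,\phi^2)$ of wave maps on $\R^2$.

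The projection of $\phi^1$ to $U/K$ is periodic in $x$, and we approximate it by time-periodic wave maps. Their nearby lifts to $N_1$ have the same monodromy in $x$ as $\phi^1$. They have an integer period in time, because the covering is finite.

The map $\phi^2$ solves the linear wave equation. So $\phi^2(x,t+1)=\phi^2(x,t)+b$, where $b$ is its mean velocity. By adding a small linear function of $t$ we achieve $b\in\Pi_0\otimes\mathbb Q$. The resulting pairs descend to wave maps $\R/\Z\times\R\to N$ with an integer period in time.
\end{proof}

\begin{corollary}
The Cauchy data of time-periodic wave maps into $N$ are dense in the energy space $H^1\times L^2$. The smooth Cauchy data that are recurrent in the $C^\infty$-topology contain a dense $G_\delta$-set.
\end{corollary}

\begin{proof}
Smooth data are dense in the energy space, which gives the first claim. Let $d$ be a metric for the $C^\infty$-topology, and let $\cl F$ be the time-one map. The sets $\bigcup_{n\ge k}\{u:d(\cl F^nu,u)<1/k\}$ are open. They contain all periodic points of $\cl F$, so they are dense by Theorem \ref{T:main}. Their intersection consists of recurrent data.
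\end{proof}

\end{document}
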